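\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newcommand{\C}{\mathbf C}
\newcommand{\B}{\mathbf B}
\newcommand{\T}{\mathbf T}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\hd}[2]{\medskip\noindent #1) {\bf #2.}\par\smallskip\noindent}

\title{Levi-flat hypersurfaces and surfaces of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32E20, 32V40}
\keywords{Levi-flat Plateau problem, polynomial hull, holomorphic disc}

\begin{document}

\begin{abstract}
We prove that almost every level surface of a smooth function on the unit sphere of $\C^2$ bounds a rectifiable Levi-flat hypersurface, whatever its genus or knot type. Almost every point of this hypersurface lies on a holomorphic disc contained in it and attached almost everywhere to the surface.
\end{abstract}

\maketitle

\section*{0. Introduction}

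The subject of this paper is the Plateau problem for Levi-flat hypersurfaces: does a closed surface in the unit sphere $S^3$ of $\C^2$ bound, in the unit ball $\B$, a real hypersurface foliated by holomorphic curves?

The {\it polynomial hull} $\hat K$ of a compact set $K$ consists of the points at which every polynomial is bounded by its maximum on $K$. A closed surface cuts $S^3$ into two sides, so there is a natural candidate, the boundary in $\B$ of the hull of one side. The difficulty is to find curves in it. A nontrivial hull may contain no holomorphic disc at all \cite{We}, even when it is quite thick \cite{Du}.

The known answers, in the sphere or in related pseudoconvex boundaries, all assume a special topology or a special position. Spheres were treated by Bedford and Gaveau \cite{BG}, then in the generic case by Bedford and Klingenberg \cite{BK} and Kruzhilin \cite{Kr}. Graphs over the boundary of a domain of $\C\times\mathbf R$ were treated by S\l odkowski and Tomassini \cite{ST}, Shcherbina \cite{Sh}, and Chirka and Shcherbina \cite{CS}. Forstneri\v c \cite{Fo} and Duval and Lawrence \cite{DL} filled certain tori fibered over the circle. Duval and Gayet \cite{DG} reached generic unknotted totally real tori of $S^3$, leaving aside the regularity of the resulting set. We know of no general result for knotted tori, or in higher genus apart from graphs.

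Here no assumption is made on the topology or on the complex tangencies.

\begin{theorem}
Let $\varphi$ be a smooth real function on $S^3$. Put $S_t=\{\varphi=t\}$ and $K_t=\{\varphi\le t\}$, and let $M_t$ be the boundary of $\hat K_t$ in $\B$. For almost every $t$, $M_t$ is a Levi-flat hypersurface bounded by $S_t$, in the following sense.

{\rm (i)} $M_t$ is rectifiable and has finite three-dimensional measure. Suitably oriented, it is an integral current with boundary $S_t$.

{\rm (ii)} $M_t$ contains pairwise disjoint, injectively immersed Riemann surfaces whose union is dense and has full measure in $M_t$.

{\rm (iii)} Each of them is the image of a holomorphic immersion of the unit disc whose radial limits lie almost everywhere in $S_t$.
\end{theorem}

We call these Riemann surfaces the {\it leaves}. Every closed surface of $S^3$ is a regular level of some function, so the theorem applies to almost all the surfaces parallel to it. The solution is a weak one: we do not prove that $M_t$ is a manifold. Some levels have to be discarded, as shown by the following

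\smallskip\noindent{\bf Example.} For $\varphi=\re(zw)$ the hypersurface $M_t$ is $\{\re(zw)=t\}$, foliated by level curves of $zw$. When $t=0$ two leaves cross at the origin. If instead $\varphi\ge0$ vanishes exactly on a compact set whose hull is nontrivial and contains no disc (see \cite{Du}), then $M_0$ is nonempty and has no leaf.

\smallskip
The proof bears some resemblance to that of \cite{DG}. Leaves need not be compact, so one unwinds a solid torus in a covering, solves there by discs a compact problem involving more and more periods, and passes to the limit. In \cite{DG} the solid torus is a side of the given torus, and the discs come from \cite{BK}. We unwind instead an auxiliary wall $\{|Z|=1\}$, where $Z$ is a polynomial, and we get the discs by minimization.

The hulls $\hat K_t$ are the sublevel sets of a Lipschitz function $v$. Take a point where $dv\ne0$. Among the discs centred near it whose boundary turns around the wall, we select one on which $v$ is as small as possible. If it were very ramified, a small motion of its boundary would move its centre a long way, and $v$ would be almost flat there. So its size is bounded below, independently of the number of turns. The coordinate of the covering serves to keep this disc immersed. The limit discs are pieces of leaves, and almost every point of almost every level has $dv\neq0$.

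Extremal discs and their Euler equations go back to Poletsky \cite{P1,P2}. Our estimate is a relative of the subharmonicity found by Bedford and Burns \cite{BB} along the leaves of a smooth Monge--Amp\`ere foliation. For the existence of such foliations in low regularity, which is a different question, see \cite{Du} and the recent \cite{YY}.

We write $x=(z,w)$ and $\|x\|=\max(|z|,|w|)$. The unit disc is $D$, its boundary is $\T$, and $\int$ is the mean value on $\T$. The complex Hessian of a function $\psi$, seen as a Hermitian form, is $\psi''$. We abbreviate plurisubharmonic to psh.

\section*{1. Background}

\hd{a}{Hulls}
We use three standard facts \cite{St,P2}. A psh function on $\C^2$ is bounded on $\hat K$ by its maximum on $K$. If $\Pi$ is a compact set disjoint from $K$, then $\hat K\cap\Pi$ lies in the hull of $\hat K\cap\partial\Pi$ (Rossi). If $a\in\hat X$, there is a uniformly bounded sequence of maps $f_j$, holomorphic near $\bar D$, such that $f_j(0)=a$ and $\operatorname{dist}(f_j,X)\to0$ in measure on $\T$ (Poletsky).

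If two compact sets cover $S^3$, their hulls cover $\B$ (compare \cite{Ba}). Otherwise there are polynomials $P_1,P_2$ equal to $1$ at some point of $\B$, with $|P_i|<1$ on the $i$-th set. Then $|P_1|<1$ on $\{P_1=P_2\}\cap S^3$, against the maximum principle on $\{P_1=P_2\}$.

\hd{b}{Functions on the disc}
All our Blaschke products are finite and vanish at $0$. If $\beta$ has zeros $a_1,\dots,a_d$, then on $\T$
\begin{equation}\label{der}
|\beta'(\zeta)|=\sum\frac{1-|a_j|^2}{|\zeta-a_j|^2}\ge\frac12\sum(1-|a_j|).
\end{equation}
The map $\beta:\T\to\T$ is a covering of degree $d$, so $\beta=\tau^d$ for an orientation preserving diffeomorphism $\tau$ of $\T$. We call $\tau$ a {\it root} of $\beta$. By the Rad\'o--Kneser--Choquet theorem \cite{Dr}, the harmonic extension $H$ of $\tau$ has positive Jacobian. In particular {\it $\partial H$ has no zero in $D$.}

Let $(g_j)$ be bounded in $H^\infty$, with $g_j(0)=0$ and $|g_j|\to1$ in measure on $\T$. Then {\it there are Blaschke products $\beta_j$ with $\int|g_j-\beta_j|^2\to0$.} Indeed, the outer function of modulus $\min(1,1/|g_j|)$ which is positive at $0$ tends to $1$ in $L^2$. Multiplying by it, we may assume $|g_j|\le1$. By Carath\'eodory's theorem \cite{Ga}, $g_j$ is then a weak limit of Blaschke products. Their squared distance to $g_j$ tends to $1-\int|g_j|^2$, which is small.

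We also need the matrix form of Szeg\H o's theorem \cite{HL}. Let $W$ be an integrable function on $\T$ whose values are Hermitian forms bounded below by a fixed positive form. Then
$$\xi_0\mapsto\inf\Big\{\int W(\xi)\ :\ \xi\text{ a polynomial map},\ \xi(0)=\xi_0\Big\}$$
is a Hermitian form with determinant $\exp\int\log\det W$.

\hd{c}{The hull function}
On $\bar\B$ put $v(x)=\min\{t: x\in\hat K_t\}$, so that $\{v\le t\}=\hat K_t$. Note that $v$ satisfies the maximum principle on holomorphic discs in $\B$.

Extend $\varphi$ to a smooth function with compact support, and put
$$\varphi^\pm=\varphi\mp A\log\frac{1+|x|^2}2 .$$
For $A$ large, $\varphi^-$ and $-\varphi^+$ are psh on $\C^2$. Let $L$ be a Lipschitz constant for both. On $\bar\B$ we have
$$\varphi^-\le v\le\varphi^+.$$
The first inequality holds because $\varphi^-$ is psh. For the second, if $t>\varphi^+(x)$ then $x$ is outside the hull of $\{\varphi\ge t\}\cap S^3$, hence inside $\hat K_t$ by \S1 a). Thus $v=\varphi$ on $S^3$. We extend $v$ by $\varphi^-$ outside the ball.

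\begin{lemma}
The function $v$ is $L$-Lipschitz on $\C^2$. It is a uniform limit of $L$-Lipschitz functions $\phi$ such that $e^{k\phi}$ is psh for all large $k$.
\end{lemma}

\noindent{\it Proof.} We follow the translation argument of Walsh \cite{Wa}. Let $\mathcal F$ be the family of continuous functions $\phi$ on $\C^2$ such that $\phi\le\varphi^-$ outside $\B$ and $e^{k\phi}$ is psh for all large $k$. It contains $\varphi^-$ and is stable under maxima. Its members are $\le v$ by \S1 a).

In fact $\sup\mathcal F=v$. Given $x\in\B$ and $t<v(x)$, take a polynomial $P$ with $P(x)=1$ and $|P|\le\frac12$ on $K_t$. Take a smooth function $\chi<t$ with $\chi'>0$, such that $\chi<\min_{S^3}\varphi$ on $[0,\frac14]$ and $\chi(1)$ is close to $t$. Then $\chi(|P|^2)<\varphi$ on $S^3$, and $e^{k\chi}$ is convex on any given compact interval for $k$ large. So the function equal to $\max(\chi(|P|^2),\varphi^-)$ in $\B$ and to $\varphi^-$ outside belongs to $\mathcal F$.

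For $x\notin\B$ we have $v(x+h)\le v(x)+L|h|$. This is clear if $x+h\notin\B$. Otherwise cut the segment at a point of $S^3$ and use $v\le\varphi^+$. Hence $\phi(\cdot+h)-L|h|$ belongs to $\mathcal F$ whenever $\phi$ does, and $v$ is $L$-Lipschitz. By compactness some $\phi\in\mathcal F$ is uniformly close to $v$. Replace it by $\sup_h(\phi(\cdot+h)-L|h|)$, which is $L$-Lipschitz and lies between $\phi$ and $v$. \qed

\section*{2. Proof of the theorem}

\hd{a}{Unwinding}
We first isolate the minimization problem. Fix a polynomial $Z$, constants $\Lambda,k>0$, and a smooth psh function $\Psi$ on $\C^2$. Assume that $\Psi$ is comparable to $e^{k\|x\|}$ and that its derivatives up to order three are $O(\Psi)$.

A {\it pair} $(\beta,f)$ consists of a Blaschke product $\beta$ and a map $f\in H^2(D,\C^2)$ with $\int\Psi(f)<\infty$. Its {\it centre} is $f(0)$ and its {\it cost} is
$$I(\beta,f)=\int\Psi(f)+\Lambda\int|Z(f)-\beta|^2.$$
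For large $\Lambda$, a pair of moderate cost has its boundary near the wall $\{|Z|=1\}$, and the degree of $\beta$ counts the turns around it.

By convexity, the functions $e^{k\|f(\rho\zeta)\|}$, $\rho<1$, are dominated by Poisson means of $e^{k\|f\|}$, so they are uniformly integrable. Hence $\int\Psi(f(\rho\,\cdot))$ increases to $\int\Psi(f)$. In particular
\begin{equation}\label{mean}
\int\Psi(f)\ge\Psi(f(0)),\qquad \int|Z(f)-\beta|^2\ge|Z(f(0))|^2.
\end{equation}

Let $U$ be an open ball and $\theta$ a smooth strictly psh function near $\bar U$.

\begin{lemma}
Suppose that $I(\beta,f)\ge\theta(f(0))$ for all pairs centred on $\partial U$, and that $I(\beta,f)<\theta(f(0))$ for some pair centred in $U$. Then there is a pair centred at a point $x\in U$ such that $I(\beta,f)\le\theta(x)$ and
\begin{equation}\label{key}
\det\theta''(x)\le2\,|\beta'(0)|^2\exp\int\log\frac{\det W}{|\beta'|^2}
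\end{equation}
for every $W$ as in {\rm \S1 b)} which dominates $\Psi''+\Lambda|dZ|^2$ along $f|_\T$.
\end{lemma}

The proof takes up this subsection and the next. Let $d$ be the degree of $\beta$. A root $\tau$ of $\beta$ lifts the boundary of the pair to the $d$-fold cyclic covering of $\T\times\C^2$, where it goes round exactly once. We record this in an extra unknown $y\in H^2(D)$, by putting
$$J=I(\beta,f)-\theta(f(0))+\delta\Big(\int|y-\tau|^2-\tfrac12|y(0)|^2+3d\Big).$$
We minimize $J$ over all $(\beta,\tau,f,y)$ with $f(0)\in\bar U$, the degree being free. The bracket is at least $3d-1$, because $|y(0)-m|^2-\frac12|y(0)|^2\ge-|m|^2$ for $m=\int\tau$. It equals $3d+1$ for $y=0$. Fix $\delta>0$ so small that $\inf J<0$.

The infimum is attained. Along a minimizing sequence $d$ is bounded, $y_j$ is bounded in $H^2$, and $f_j$ is bounded in every $H^p$ with $p<\infty$. After extraction $d$ is constant, $f_j$ and $y_j$ converge locally uniformly to $f$ and $y$, and $\beta_j$ converges in $L^2$ to a Blaschke product $\beta$ of degree $d'\le d$. The term $\int\Psi(f)$ is a supremum of means on inner circles, and $Z(f_j)$ converges weakly to $Z(f)$. Hence $I(\beta,f)\le\liminf I(\beta_j,f_j)$. If $d'<d$, the pair $(\beta,f)$ with $y=0$ would give
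$$J\le\inf J+\delta\big((3d'+1)-(3d-1)\big)<\inf J.$$
So $d'=d$. Then $\beta_j$ converges uniformly, and so do the roots after a further extraction. The limit is a minimizer.

Since $J<0$, the centre $x$ of this minimizer lies in $U$, and $I(\beta,f)<\theta(x)$. Minimality in $y$ says that $y$ and $\tau$ have the same Fourier coefficients of positive index. So $y'=\partial H$ with $H$ as in \S1 b), and
$$y'\text{ has no zero in }D.$$
This is what the covering is for: the disc $F=(f,y)$ is immersed in $\C^3$.

\hd{b}{Variation of the disc}
Put
$$\Phi(\tau,x,y)=\Psi(x)+\Lambda|Z(x)-\tau^d|^2+\delta|y-\tau|^2,\qquad\Theta(x,y)=\theta(x)+\tfrac\delta2|y|^2,$$
so that $J=\int\Phi(\tau,F)-\Theta(F(0))+3\delta d$. Derivatives of $\Phi$ are taken in $(x,y)$ and evaluated at $(\tau,F)$. Those of $\Theta$ are evaluated at $F(0)$.

Let $b$ be holomorphic near $\bar D$ with $b(0)=0$. Let $s$ be a rational map to $\C^3$, without poles on $\T$, such that
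$$h=s+F'b/\beta'$$
is holomorphic in $D$. We claim that
\begin{equation}\label{second}
\Theta''(h(0))\le\int\Phi''(s).
\end{equation}

We first build the variation. For small complex $\alpha$ put $\beta_\alpha=\beta+\alpha b$. The equation $\beta_\alpha\circ g_\alpha=\beta$ defines, near $\T$, an injective map $g_\alpha=\mathrm{id}-\alpha b/\beta'+O(\alpha^2)$ which is holomorphic in $(\alpha,\zeta)$. Let $D_\alpha$ be the domain bounded by $g_\alpha(\T)$.

The map $(F+\alpha s)\circ g_\alpha^{-1}$ is holomorphic in $D_\alpha$ near the boundary. Near a fixed circle of $D$ close to $\T$, it equals $F+\alpha h+O(\alpha^2)$. So the negative part of its Laurent series on this circle is $O(\alpha^2)$, uniformly near $\T$. Subtracting this negative part, we get a map $F_\alpha$ holomorphic in $D_\alpha$ with
$$F_\alpha\circ g_\alpha-F=\alpha s+O(\alpha^2)\ \text{ on }\T,\qquad F_\alpha(0)=F(0)+\alpha h(0)+O(\alpha^2).$$
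Both expressions are holomorphic in $\alpha$, the first one with values in $L^\infty$.

Compose $\beta_\alpha$, $\tau\circ g_\alpha^{-1}$ and $F_\alpha$ with a Riemann map of $D_\alpha$ fixing $0$. This gives a competitor of degree $d$, for which
$$J(\alpha)=\int\Phi(\tau,F_\alpha\circ g_\alpha)\,\omega_\alpha-\Theta(F_\alpha(0))+3\delta d.$$
Here $\omega_\alpha$ is the density of the harmonic measure of $D_\alpha$ at $0$, pulled back by $g_\alpha$. It is smooth in $(\alpha,\zeta)$, say
$$\omega_\alpha=1+\alpha\bar\lambda+\bar\alpha\lambda+|\alpha|^2\mu+\re(\alpha^2\nu)+O(|\alpha|^3).$$
For $G$ holomorphic near $\bar D$ we have $\int(G\circ g_\alpha)\,\omega_\alpha=G(0)$. The coefficients of $\bar\alpha$, $\alpha$ and $|\alpha|^2$ give
\begin{equation}\label{harm}
\int G\lambda=0,\qquad\int G\bar\lambda=\int G'b/\beta',\qquad\int G\mu=\int G'b\lambda/\beta'.
\end{equation}
By the first identity, $\lambda$ extends holomorphically to $D$ and $\lambda(0)=0$.

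For a function holomorphic in a thin annulus of $D$ along $\T$, let $[\,\cdot\,]$ denote the constant term of its Laurent series. Put $E=\Phi(\tau,F)$ and $p=\partial\Phi(\tau,F)$, which are both integrable. Write the Poisson integral of $E$ as $2\re e$, with $e$ holomorphic. Apply (\ref{harm}) to $G=e(\rho\,\cdot)$ and let $\rho\to1$. As $\mu$ is real, we obtain
$$\int E\bar\lambda=[e'b/\beta'],\qquad\int E\mu=2\re\,[e'b\lambda/\beta'].$$

The assumptions on $\Psi$ allow us to expand $J(\alpha)$ to second order under the integral. By minimality the coefficient of $\alpha$ vanishes:
$$\int E\bar\lambda+\int p\cdot s-\partial\Theta\cdot h(0)=0.$$
Take first $b=0$ and $s$ polynomial. Then $\lambda=0$, and we see that $p\in H^1$ with $p(0)=\partial\Theta$. For general $b$ it follows that
$$\int p\cdot s=p(0)\cdot h(0)-[p\cdot F'b/\beta'].$$
So the condition reads $[qb]=0$, where
$$q=(e'-p\cdot F')/\beta'.$$
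Every $b=\zeta^j$ with $j\ge1$ is allowed, taking for $-s$ the polar part of $F'b/\beta'$. Hence $q$ is holomorphic in $D$.

The coefficient of $|\alpha|^2$ is nonnegative, and it equals
$$\int\Phi''(s)-\Theta''(h(0))+\int E\mu+2\re\int(p\cdot s)\lambda.$$
Since $\lambda(0)=0$, we have $\int(p\cdot s)\lambda=-[p\cdot F'b\lambda/\beta']$. So the last two terms add up to $2\re\,[qb\lambda]$, which is zero. This proves (\ref{second}).

It remains to choose $b$ and $s$. If $\beta'(0)=0$, the choice $b=\beta'$, $s=0$ gives $\Theta''(F'(0))\le0$. This is impossible because $y'(0)\ne0$. So $\beta'(0)\ne0$.

As $y'$ has no zero, there is a polynomial map $\kappa$ to $\C^2$ such that $\kappa-f'/y'$ is divisible by $\beta'$ in $D$. Let $N_\beta$ be the matrix whose columns are $(1,0,0)$, $(0,1,0)$ and $(\kappa,1)/\beta'$. Its determinant is $1/\beta'$. Given a polynomial map $\xi$ to $\C^3$, put $s=N_\beta\xi$. Choose a polynomial $b$ such that $b(0)=0$ and $\xi_3+y'b$ is divisible by $\beta'$ in $D$. Modulo maps holomorphic in $D$,
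$$s+F'b/\beta'\equiv(\kappa,1)(\xi_3+y'b)/\beta'\equiv0,$$
so this choice is allowed. Moreover $h(0)=s(0)$. Thus (\ref{second}) gives
$$\Theta''\big(N_\beta(0)\xi(0)\big)\le\int(W\oplus\delta)(N_\beta\xi).$$
Take the infimum over $\xi$ with $\xi(0)$ fixed, then take determinants. By Szeg\H o's theorem,
$$\frac\delta2\cdot\frac{\det\theta''(x)}{|\beta'(0)|^2}\le\delta\exp\int\log\frac{\det W}{|\beta'|^2}.$$
This is (\ref{key}), and the lemma is proved. \qed

\hd{c}{Convergence of the discs}
We return to the hull function. From now on $c$ and $C$ denote positive absolute constants.

\begin{lemma}
Suppose that $v$ is differentiable at $a\in\B$ and that $dv(a)\ne0$. Put $\Delta=1-|a|$. Then there is a holomorphic map $f$ from $D$ to the ball of centre $a$ and radius $2\Delta/3$ such that
$$f(0)=a,\qquad v\circ f\le v(a),\qquad|f'(0)|\ge c\,\Delta\,|dv(a)|/L.$$
\end{lemma}

\noindent{\it Proof.} Change coordinates by a complex similarity and normalize $v$ as follows. The point $a$ is $(\frac12,0)$ and lies at distance $3$ from the sphere. The function $v$ is $1$-Lipschitz and $v(a)=0$. The differential $dv(a)$ vanishes on the $z$-axis. Put $\gamma=|dv(a)|$ and
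$$u=\max(v,\|x\|-1).$$
It is enough to find $f$ with $f(0)=a$, $u\circ f\le0$ and $|f'(0)|\ge c\gamma$.

We choose in this order a large integer $n$, a large $k\ge n^2$, and a large $\Lambda$. The wall is given by
$$Z=z^n+w^n-2^{-n}.$$

By \S1 c) there is a $1$-Lipschitz function $\phi_0$ within $1/2n$ of $u$ such that $e^{k_0\phi_0}$ is psh for some $k_0$. Define $e^{k_0\phi}$ as the convolution of $e^{k_0\phi_0}$ with a smoothing kernel of radius $1/2n$. Then $\phi$ is $1$-Lipschitz, its derivatives are bounded, and $|\phi-u|\le1/n$. Since $v$ grows logarithmically, $\phi-\|x\|$ is bounded. So for $k$ large the function $\Psi=e^{k\phi}$ satisfies the assumptions of \S2 a), and $\Psi''\le k^2\Psi\,\mathrm{Id}$.

\smallskip
We first find a pair centred at $a$ with
\begin{equation}\label{start}
I(\beta,f)<e^{6k/n}.
\end{equation}
Put $X=\{|Z|=1,\ u\le4/n\}$. We claim that $a\in\hat X$. The polyhedron $\Pi=\{|Z|\le1,\ \|x\|^n\le3\}$ contains $a$ and lies in the ball. By Rossi's principle, $a$ is in the hull of $\{v\le0\}\cap\partial\Pi$. On this set $u\le2/n$. So a point $(z_0,w_0)$ of it belongs to $X$, unless $|Z|<1$ and, say, $|z_0|^n=3$. In that case the point lies on the disc
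$$\zeta\mapsto\big(z_0,(\zeta+2^{-n}-z_0^n)^{1/n}\big),\qquad\zeta\in\bar D,$$
for a suitable branch. This disc has diameter at most $2/n$, and $Z=\zeta$ on it, so its boundary is in $X$. The claim follows.

Let $f_j$ be Poletsky discs for $a$ and $X$. Then $\limsup\int\Psi(f_j)\le e^{5k/n}$. By \S1 b) there are Blaschke products $\beta_j$ with $\int|Z(f_j)-\beta_j|^2\to0$. For large $j$ we get (\ref{start}).

\smallskip
Next we choose $\theta$. Let $U$ be the ball of centre $a$ and radius $r=32/(\gamma n)$. Put
$$\ell(x)=\frac6n+dv(a)(x-a)-\frac\gamma{4r}|x-a|^2,\qquad\theta=e^{k\ell}+\frac\Lambda2|Z|^2.$$
On $\partial U$ we have $\ell=dv(a)(x-a)-2/n$. By differentiability at $a$, this is at most $\phi$ when $n$ is large. So (\ref{mean}) gives $I\ge\theta(f(0))$ for pairs centred on $\partial U$. The pair (\ref{start}) has $I<\theta(a)$.

On $\bar U$ we have $\ell\le38/n$ and $|d\ell-dv(a)|\le\gamma/2$. The vector $V=(-Z_w,Z_z)$ spans the kernel of $dZ$ and has length $|dZ|>0$. It is almost parallel to the $w$-axis, so $|\partial\ell(V)|\ge\gamma|dZ|/8$. For $k$ large this yields
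$$(e^{k\ell})''(V)\ge c\,k^2\gamma^2e^{k\ell}|dZ|^2.$$
Now $\det\theta''=\det(e^{k\ell})''+\frac\Lambda2(e^{k\ell})''(V)$. Hence for $\Lambda$ large $\theta$ is strictly psh near $\bar U$, and on $\bar U$
\begin{equation}\label{low}
\det\theta''\ge c\,\Lambda k^2\gamma^2e^{k\ell}|dZ|^2.
\end{equation}

\smallskip
Let $(\beta,f)$ be the pair given by the lemma of \S2 a), and let $x\in U$ be its centre. From $I\le\theta(x)$ and (\ref{mean}) we get
\begin{equation}\label{cost}
\int\Psi(f)+\frac\Lambda2\int|Z(f)-\beta|^2\le e^{k\ell(x)}\le e^{38k/n}.
\end{equation}
In particular $\int e^{k(\|f\|-1)}\le e^{39k/n}$. By H\"older's inequality $\int\|f\|^{2n}\le e^{78}$. Therefore $\int|dZ(f)|^2\le Cn^2$, and $\int\|f\|^2\le2$ for $n$ large.

Take $W=k^2\Psi\,\mathrm{Id}+\Lambda|dZ|^2$ along $f$. Its determinant is $k^2\Psi\,(k^2\Psi+\Lambda|dZ|^2)$. Jensen's inequality, applied to each factor, gives for $\Lambda$ large
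\begin{equation}\label{up}
\exp\int\log\det W\le C\,\Lambda n^2k^2e^{k\ell(x)}.
\end{equation}

The factor $n^2$ is compensated by $\beta'$. Indeed, the bound $\int\|f\|^2\le2$ gives $\|f\|\le\frac23$ on $\{|\zeta|\le\frac1{10}\}$. There $|Z(f)|\le3(\frac23)^n$, and so $|\beta|\le4(\frac23)^n$ by (\ref{cost}), for $\Lambda$ large. Jensen's formula on the circle of radius $\frac1{10}$ shows that the zeros of $\beta$ satisfy
$$10\sum(1-|a_j|)\ge-\sum\log\max\big(|a_j|,\tfrac1{10}\big)\ge cn.$$
By (\ref{der}), $|\beta'|\ge cn$ on $\T$.

Insert this bound, (\ref{low}) and (\ref{up}) in (\ref{key}). The parameters cancel and we are left with
$$|\beta'(0)|\ge c\,\gamma\,|dZ(x)|.$$
By (\ref{cost}), the difference between $\beta'(0)$ and $dZ(x)f'(0)$ is $O(\Lambda^{-1/2})$ for fixed $n$ and $k$. Taking $\Lambda$ large we obtain $|f'(0)|\ge c\gamma$. This bound does not involve the degree of $\beta$.

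Finally $\Psi\circ f$ is subharmonic, so (\ref{cost}) gives
$$u(f(\zeta))\le\frac{39}n+\frac1k\log\frac2{1-|\zeta|}.$$
Let $n\to\infty$. The maps $f$ are bounded in $H^2$ and their centres tend to $a$. Any limit of them has the required properties. \qed

\hd{d}{The leaves}
Define the {\it slope} $\sigma(x)$ as the limit, when $r\to0$, of the Lipschitz constant of $v$ on the ball of centre $x$ and radius $r$. This constant is also the essential supremum of $|dv|$ on that ball. The slope is upper semicontinuous, and $\sigma\ge|dv|$ at points of differentiability.

\begin{lemma}
Let $f$ be holomorphic near $\bar D$ with values in $\B$, and put $a=f(0)$. Suppose that $v\circ f\le v(a)$, and that $v$ is differentiable at $a$ with $dv(a)\ne0$. Then $v\circ f$ is constant on $\bar D$, and
$$\log|dv(a)|\le\int\log\sigma(f).$$
\end{lemma}

\noindent{\it Proof.} On $\T$, let $\sigma_*$ equal $\sigma(f)$ where $v(f)=v(a)$, and $0$ elsewhere. It is upper semicontinuous. Take a smooth function $m>\sigma_*$, and let $g$ be the outer function of modulus $1/m$ with $g(0)>0$. Let $\eta$ be the unit vector along the gradient of $v$ at $a$.

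By compactness, for small $\epsilon>0$ we have $v(f+\epsilon g\eta)\le v(a)+\epsilon$ on $\T$. By the maximum principle the same holds at $0$. Hence $g(0)|dv(a)|\le1$, that is $\log|dv(a)|\le\int\log m$. Letting $m$ decrease to $\sigma_*$, we get $\log|dv(a)|\le\int\log\sigma_*$.

This gives the inequality. It also forces $\sigma_*>0$ almost everywhere, so $v(f)=v(a)$ on $\T$. The same argument applies on smaller circles. \qed

\smallskip
Call {\it level disc} a holomorphic map $D\to\B$ along which $v$ is constant. By the lemma, the discs of \S2 c) are level discs.

Let $x\in\B$ with $\sigma(x)>0$. Since $dv$ vanishes almost everywhere on $\{v=v(x)\}$, there are points of differentiability $a_j\to x$ with $v(a_j)\ne v(x)$ and $|dv(a_j)|\to\sigma(x)$. A subsequence of their discs $f_j$ converges to a level disc $f_x$ centred at $x$, with
\begin{equation}\label{size}
|f_x'(0)|\ge c\,(1-|x|)\,\sigma(x)/L.
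\end{equation}

Say that two level discs {\it cross} if they have the same centre, are immersed there, and define different germs of curves. If $f$ crosses $g$, then by Hurwitz's theorem every level disc close to $f$ meets $g$, so it has the same level as $f$. This has two consequences. First, $f_x$ crosses no level disc, since it is a limit of discs of other levels. Second, the space of level discs is separable and the level is locally constant near each disc that crosses another. So crossings occur in only countably many levels.

Consider all the germs of smooth holomorphic curves in $\B$ along which $v$ is constant. With the usual topology on germs, they form a disjoint union of Riemann surfaces immersed in $\B$. A {\it leaf} is a component on which $\sigma$ is not identically zero. Every point of positive slope lies on a leaf, whose germ there is that of $f_x$. In a level without crossings, the leaves are pairwise disjoint and injectively immersed.

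The function $\log\sigma$ is subharmonic on each leaf. It is enough to check the mean value inequality at a point $x$ with $\sigma(x)>0$. A small disc of the leaf centred there has the form $f_x\circ g$, where $g:\bar D\to D$ fixes $0$. Apply the lemma to $f_j\circ g$, then pass to the limit using upper semicontinuity and Fatou's lemma.

\begin{lemma}
A leaf of level $t$ is the image of a holomorphic immersion $D\to\B$ with almost all its radial limits in $S_t$.
\end{lemma}

\noindent{\it Proof.} A leaf carries nonconstant bounded holomorphic functions, so its universal covering is $D$. Let $F:D\to\B$ be the resulting immersion. The function $\log\sigma(F)$ is subharmonic, bounded above, and not identically $-\infty$. By Fatou's lemma, for almost every $\zeta\in\T$ there are radii $r_j\to1$ such that $\sigma$ stays bounded away from $0$ at the points $x_j=F(r_j\zeta)$. For almost every $\zeta$ the map $F$ also has a nontangential limit, and then $(1-r^2)|F'(r\zeta)|\to0$ by Cauchy's estimate.

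Suppose that this limit lies in $\B$. By (\ref{size}), $|f_{x_j}'(0)|$ is bounded below. So the maps $f_{x_j}$ are immersions on a fixed disc $\{|\zeta|<\rho\}$. There they lift to the leaf, and then to $D$, sending $0$ to $r_j\zeta$. The Schwarz lemma gives
$$\rho\,|f_{x_j}'(0)|\le(1-r_j^2)\,|F'(r_j\zeta)|,$$
a contradiction. So the limit lies on $S^3$, and it lies in $S_t$ by continuity of $v$. \qed

\hd{e}{Choice of the level}
Discard the critical values of $\varphi$, the levels containing a crossing, and the values of $v$ at its local extrema. These form a set of measure zero, the last two families being countable.

For any other $t$, each point of $\{v=t\}\cap\B$ is a limit of points where $v>t$ and of points where $v<t$. So $M_t=\{v=t\}\cap\B$. Moreover $M_t$ separates every small ball centred on it, and therefore has positive three-dimensional measure in that ball.

Since $v$ is Lipschitz, the coarea formula and the slicing theory of currents apply \cite[3.2 and 4.3]{Fe}. For almost every $t$ the set $M_t$ is rectifiable and has finite measure, and it represents the slice of $[\B]$ by $v$. Up to sign, the boundary of this slice is the slice of $[S^3]$ by $\varphi$, which is $[S_t]$. This is (i).

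The integral of $|dv|$ vanishes on the set where $dv$ is zero or does not exist. By the coarea formula, for almost every $t$ this set has measure zero in $M_t$. So almost every point of $M_t$ has positive slope and lies on a leaf. The union of the leaves is then dense in $M_t$ as well. This is (ii), and (iii) is the last lemma. \qed

\medskip\noindent{\bf Final remark.} The lower bound (\ref{size}) holds on every level. On each compact subset of $\B$ where $\sigma\ge\epsilon$, the leaves thus have a uniform size. They also vary continuously there, by normal families and the absence of crossings. The whole of the singular behaviour is therefore concentrated near $\{\sigma=0\}$. In the first case of the Example this set is the vertex of the cone $\{\re(zw)=0\}$. We do not know whether $M_t$ is a manifold for generic $\varphi$ and $t$.

\end{document}
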